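# Dynamical Gauge Fields from Composite Links: A Proof of the Coulomb Phase at Finite Spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** An atomic simulator offers only finitely many states per link. I prove that this can be enough to obtain the large distance behavior of a gauge theory. In three space dimensions, U(1) links built as bilinears of site variables, with a large but fixed number of particles per link, give deconfined static charges and gapless photons, uniformly in the volume. The result covers an interval of couplings that includes $g=0$. It establishes the large-spin Coulomb phase that Chandrasekharan conjectured for the U(1) quantum link model in 1998.

**Contents**

1. Introduction
2. The need for a fixed number of particles
3. The links
4. The plaquettes
5. The monopoles
6. The charges and the photons
7. Remaining challenges
8. Conclusions

## 1. Introduction

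Cold atoms are now a serious tool for the study of lattice gauge theories [2]. In an early proposal, Meurice [1] suggested building each link variable from the site variables at its two ends and giving these composites a plaquette interaction. His motivation was that only dynamical gauge fields capture the large distance physics. Whether the composites actually do so was left open.

With finitely many constituents, such a theory is a quantum link model [3]. Its link operators are not unitary and do not commute with their adjoints. The following was known about the U(1) case in three space dimensions.

- Guth [4] and Fröhlich and Spencer [5] proved deconfinement at weak coupling for the Euclidean theory with ordinary U(1) links. Ref. [5] also treats large cyclic groups. These proofs use commuting links and an exact duality.
- Chandrasekharan [6] conjectured, from a large-spin expansion, that the quantum link model has a Coulomb phase at large finite spin, even at $g=0$.
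- There are field-theoretic arguments and numerical evidence for related spin-1/2 models [7,8]. Ref. [9] gives small-lattice evidence and describes the existence of a Coulomb phase in quantum link models as an open question.
- Rigorous truncation bounds such as [10] let the number of states per link grow with the accuracy and the evolution time. They do not determine the phase at a fixed number of states.

In the following, I prove that the Coulomb phase exists at fixed spin. I know of no earlier proof. Several tools are borrowed and are credited where they appear. The use of decoders to identify emergent one-form symmetries is discussed in [11].

## 2. The need for a fixed number of particles

The lattice is the torus $(\mathbb Z/L\mathbb Z)^3$, where $L\ge8$ is a multiple of 4. Each link $\ell=(x,y)$ carries $2S$ bosons, shared between one mode at each end. The composite link and the electric field are

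$$u_\ell=\frac{\phi^\dagger_{\ell,x}\phi_{\ell,y}}{\sqrt{S(S+1)}},\qquad E_\ell=\tfrac12\big(\phi^\dagger_{\ell,x}\phi_{\ell,x}-\phi^\dagger_{\ell,y}\phi_{\ell,y}\big).\tag{2.1}$$

They are the normalized raising operator and the third component of a spin $S$. The Hamiltonian, multiplied by $g^2$, is

$$H=\kappa\sum_\ell E_\ell^2+\sum_p(1-\mathrm{Re}\,u_p),\qquad\kappa=g^4/2.\tag{2.2}$$

Here $u_p$ is the oriented product around the plaquette $p$, and $\mathrm{Re}\,O=(O+O^\dagger)/2$.

I write $d$ for the lattice exterior derivative and $d^*$ for its adjoint. Fields have the Euclidean scalar product and norm. Distances on the lattice are measured in the maximum norm. The letter $C$ denotes absolute constants.

For a link field $F$, let $F^\parallel$ be its orthogonal projection on the curl-free fields. A plaquette term changes $E$ by a field of the form $d^*h$, so $E^\parallel$ is conserved. It records the static charges $G_x=(\mathrm{div}E)_x$ and the three electric fluxes through the torus.

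Let $\mathcal E_0$ be the lowest energy without charges. A *vacuum* is a normalized charge-free eigenvector with this energy and a definite $E^\parallel$. Let $\Pi$ project on the span of the vacua, and put $\langle O\rangle=\mathrm{tr}(\Pi O)/\mathrm{tr}\,\Pi$. For a real link field $F$, the spectral weight at excitation energy $\omega>0$ is

$$\nu_F(\omega)=\big\langle(F\cdot E)\,\mathbf 1[H=\mathcal E_0+\omega]\,(F\cdot E)\big\rangle .$$

**Theorem.** *There are constants $S_0$, $\kappa_0>0$ and $C$ with the following property. Let $S\ge S_0$ be an integer or half-integer, let $0\le\kappa\le\kappa_0$, and put $K=C(1+\kappa S^2)$. Then, for every $L$:*

*(a) Suppose a vacuum has $E^\parallel=\Gamma$, and $\Sigma$ is an integer link field with $\|\Sigma^\parallel\|^2\le4$. Then the sector $E^\parallel=\Gamma+\Sigma^\parallel$ contains a state of energy at most $\mathcal E_0+K\|\Sigma^\parallel\|^2$.*

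*(b) For every real field $F=d^*h$ with $\|F\|=1$,*

$$\sum_{0<\omega\le K\|dF\|}\frac{\nu_F(\omega)}{\omega}\ \ge\ \frac1K .\tag{2.3}$$

The theorem gives the following signatures of a Coulomb phase.

- **Deconfinement.** Two opposite unit charges cost at most $4K$, whatever their separation. Indeed, take for $\Sigma$ a shortest path between them. In Fourier space, the gradient part of $\Sigma^\parallel$ has squared norm at most $(4L)^{-1}\sum_{n\ne0}|n|^{-2}\le13/4$, where $|n_i|\le L/2$. The constant part contributes at most $3/(4L)$.
- **No string tension.** Adding $n$ units of flux through the torus costs at most $Kn^2/L$, for $n^2\le4L$. A confining theory would give an energy proportional to $L$.
- **Photons.** A transverse wave with lattice momentum $k\neq0$ has $\|dF\|\le|k|$. For both polarizations, the electric field therefore creates excitations with energy in $(0,K|k|]$. Their contribution to the susceptibility stays bounded below as $k\to0$. For longitudinal waves $\nu_F=0$, so the response has a pinch point.

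The strategy is to embed the spins in rotors and to show that the monopoles of the rotor angles are tightly bound. They can then be removed by a local rule. This produces a magnetic field without divergence, from which I build trial states.

## 3. The links

Embed each spin in $L^2(U(1))$ by $|m\rangle=e^{i(m-S)\theta}$, with $m\in S+\mathbb Z$. Put $U=e^{i\theta}$ and extend the composite link as

$$u=U\,a(E),\qquad a(m)=\Big(1-\frac{m(m+1)}{S(S+1)}\Big)_+^{1/2}.$$

The projector $P_\ell$ on $|E_\ell|\le S$ commutes with $u_\ell$. The physical space is the range of $P=\prod_\ell P_\ell$.

Extend the electric energy to the bounded even function

$$e(m)=\kappa m^2\quad(|m|\le S),\qquad e(m)=\kappa\big[2S^2-(2S-|m|)_+^2\big]\quad(|m|\ge S).$$

Both extensions vary slowly:

$$|a(m+1)-a(m)|\le\sqrt{2/S},\qquad|e''|\le2\kappa,\qquad\mathrm{Lip}(\sqrt e)\le\sqrt\kappa .\tag{3.1}$$

**The vacuum energy is small.** Let $N$ be the integer part of $\min(S^{1/2},\kappa^{-1/3})$, and let $m_0\in\{0,\frac12\}$ be the fractional part of $S$. Draw integers $h_p$ independently and uniformly from $[-N,N]$. Take the state whose amplitudes in the electric basis are the square roots of the probabilities of $E=m_0+d^*h$.

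This state has no charges and has $|E_\ell|\le4N+1\le S$. By Cauchy–Schwarz on each set $\{h:m_0+d^*h=E\}$, its expectation of $U_p$ is at least $2N/(2N+1)$. On its support, $a\ge1-CN^2/S^2$. Hence

$$\mathcal E_0\le\delta L^3,\qquad\delta=C\big(N^{-1}+N^2S^{-2}+\kappa N^2\big).\tag{3.2}$$

The parameter

$$\eta=\max\big\{\sqrt{2/S},\ \sqrt\kappa,\ (9\delta)^{1/6}\big\}$$

tends to zero as $S\to\infty$ and $\kappa\to0$. The constants $S_0$ and $\kappa_0$ are chosen to make it small enough.

Let $D_x$ project on the states in which $G_x\ne0$ or some link at $x$ has $|E_\ell|>S$. On the rotor space, define

$$\tilde H=\sum_\ell e(E_\ell)+\sum_p(1-\mathrm{Re}\,u_p)+9\delta\sum_xD_x .$$

This operator is bounded and commutes with every $P_\ell$ and $D_x$. Write $\theta_p=(d\theta)_p$.

**Lemma 1.** *The ground space of $\tilde H$ is spanned by the vacua. For every set $Y$ of plaquettes,*

$$\tilde H-\mathcal E_0\ \ge\ \frac18\sum_{p\in Y}(1-\cos\theta_p)-2\delta|Y| .\tag{3.3}$$

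*Proof.* Divide the torus into $n=L^3/8$ blocks of $2\times2\times2$ sites. For a set $M$ of blocks, let $\mathcal E(M)$ be the bottom of the spectrum of $\tilde H+\sum_{b\in M}V_b$. I use two choices:

$$V_b=9\delta\prod_{x\in b}(1-D_x)\qquad\text{or}\qquad V_b=-\sum_{p\subset b}(1-\mathrm{Re}\,u_p).$$

For both, I claim the chessboard estimate

$$\mathcal E(M)\ge\mathcal E(\emptyset)+\frac{|M|}n\big[\mathcal E(\mathrm{all})-\mathcal E(\emptyset)\big].\tag{3.4}$$

The argument adapts [12,13] to links that cross the mirror.

Cut the torus into two equal halves by planes between blocks. Identify the halves by reflection, changing the sign of $E$ on the links parallel to the planes. Since $a(-m-1)=a(m)$, this identifies the terms of $\tilde H$ in the two halves.

A state is now a family of Hilbert–Schmidt matrices $\psi_m$, where $m$ lists the electric fields of the cut links. Its energy has the form

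$$\sum_m\mathrm{tr}\big(\psi_m\psi_m^\dagger H^-_m+\psi_m^\dagger\psi_mH^+_m\big)-\sum c\;\mathrm{Re}\,\mathrm{tr}\big(\psi_{m'}^\dagger\mathsf X\psi_m\mathsf X^T\big).$$

The real symmetric operators $H_m^\pm$ belong to the two halves and share equally the terms that depend on $m$ alone. The last sum comes from the cut plaquettes. In it, $c\ge0$ is a product of two factors $a$, and $\mathsf X$ is the real matrix $u_\ell$ or $u_\ell^\dagger$.

Put $\lambda_m=(\psi_m\psi_m^\dagger)^{1/2}$ and $\rho_m=(\psi_m^\dagger\psi_m)^{1/2}$. Then $\psi_m=\lambda_m^{1/2}W_m\rho_m^{1/2}$ with $W_m$ a partial isometry. Cauchy–Schwarz gives

$$2\big|\mathrm{tr}(\psi_{m'}^\dagger\mathsf X\psi_m\mathsf X^T)\big|\le\mathrm{tr}(\lambda_{m'}\mathsf X\lambda_m\mathsf X^T)+\mathrm{tr}(\rho_{m'}\mathsf X\rho_m\mathsf X^T).$$

The families $\lambda$ and $\rho$ have the same norm as $\psi$. Using them as trial states gives $2\mathcal E(M)\ge\mathcal E(M^-)+\mathcal E(M^+)$, where $M^\pm$ consists of one half of $M$ and its mirror image.

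The difference between the two sides of (3.4) obeys the same inequality, because $|M^-|+|M^+|=2|M|$. Reflections of a minimizer of this difference are therefore minimizers. Repeated reflection turns a minimizer into the empty set or the set of all blocks, where the difference vanishes. This proves (3.4).

By (3.2), $\mathcal E(\emptyset)\le8\delta n$. With the first choice of $V_b$, we have $\mathcal E(\mathrm{all})\ge9\delta n$, so $\mathcal E(\{b\})\ge\mathcal E(\emptyset)+\delta$. But $V_b$ vanishes on the invariant subspace where some $D_x=1$ in $b$. Thus the bottom of the spectrum of $\tilde H$ lies in the subspace where all $D_x=0$. There $\tilde H=H$, which proves the first statement.

With the second choice, $\mathcal E(\mathrm{all})\ge0$, so $\mathcal E(M)\ge\mathcal E_0-8\delta|M|$. Take for $M$ the blocks that contain a plaquette of $Y$, and average over the eight translates of the partition. Each plaquette lies inside a block for exactly two translates. Therefore

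$$\tilde H-\mathcal E_0\ge\frac14\sum_{p\in Y}(1-\mathrm{Re}\,u_p)-2\delta|Y| .$$

Finally, $u_p=U_pa_p$, where $a_p$ is a function of $E$ with $0\le a_p\le1$. Writing $1-U_p=(1-u_p)-U_p(1-a_p)$ gives

$$2(1-\cos\theta_p)\le4(1-\mathrm{Re}\,u_p)-2(1-a_p^2)+2(1-a_p)^2\le4(1-\mathrm{Re}\,u_p).$$

This yields (3.3). ∎

From now on $\psi$ is a vacuum, and $\mathbb P$ and $\mathbb E$ refer to the density $|\psi(\theta)|^2$. Taking $Y=\{p\}$ in (3.3) gives

$$\mathbb E(1-\cos\theta_p)\le16\delta .\tag{3.5}$$

## 4. The plaquettes

Rarity of large plaquette angles at one time does not exclude a dilute plasma of free monopoles. To exclude it, I need their histories.

For $\tau\ge1$, put $T=e^{-\tau(\tilde H-\mathcal E_0)}$. Then $\|T\|=1$ and $T\psi=\psi$. The terms of $\tilde H$ are built from constants, the $U_\ell^{\pm1}$, finite-rank one-link operators with smooth kernels, and averages over gauge rotations. They act on continuous functions through complex measures of bounded total variation, and so does $T$. Thus, for any $n$,

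$$\psi(\theta^0)=\int T(\theta^0,d\theta^{-1})\cdots T(\theta^{-n+1},d\theta^{-n})\,\psi(\theta^{-n}).\tag{4.1}$$

The weight need not be positive. I use (4.1) only for identities that hold history by history.

A history is a four-dimensional gauge field in the temporal gauge. Its space-like plaquette angles are $\theta_p^t$, and its time-like ones are $\theta_\ell^t-\theta_\ell^{t-1}$.

Fix a smooth periodic function $\chi$ with values in $[0,1]$, equal to 0 for $|\theta|\le\frac12$ and to 1 for $1\le|\theta|\le\pi$. For a finite set $X$ of space-time plaquettes, define $\psi_X$ by inserting $\prod_{p\in X}\chi(\theta_p)$ in (4.1), with $n$ large enough.

**Lemma 2.** *For every $\epsilon>0$ there is a $\tau$ such that, when $\eta$ is small enough, $\|\psi_X\|\le\epsilon^{|X|}$ for all $X$ and $L$.*

*Proof.* **Space-like plaquettes.** For a set $Y$ of plaquettes at one time, put

$$\chi_Y=\prod_{p\in Y}\chi(\theta_p),\qquad\Phi=\frac18\sum_{p\in Y}(1-\cos\theta_p).$$

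I use an exponential weight, in the spirit of [14]. At most $C|Y|$ terms $O$ of $\tilde H$ fail to commute with $\Phi$. Their nested commutators with $\Phi$ involve only the boundedly many plaquettes that share a link with $O$.

Each such term satisfies $\|[\Phi,[\Phi,O]]\|\le C\eta$. For a plaquette term this follows from the first bound in (3.1), and for an electric term from the second. For a penalty term it follows from $9\delta\le\eta$. Hence, for $0\le t\le\tau$,

$$\mathrm{Re}\big(e^{t\Phi}\tilde He^{-t\Phi}\big)=\cosh(t\,\mathrm{ad}\,\Phi)\,\tilde H\ \ge\ \tilde H-\eta e^{C\tau}|Y| .$$

Differentiate the squared norm of $e^{t\Phi}e^{-t(\tilde H-\mathcal E_0)}v$ and use (3.3). This gives $\|e^{\tau\Phi}T\|\le\exp(\eta e^{C\tau}|Y|)$. With $c=(1-\cos\frac12)/8$, we also have $\chi_Y\le e^{\tau\Phi-c\tau|Y|}$. Therefore

$$\|\chi_YT\|\le\epsilon_1^{|Y|},\qquad\epsilon_1=\exp(-c\tau+\eta e^{C\tau}).\tag{4.2}$$

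**Time-like plaquettes.** For a set $Z$ of links, let $T_Z$ be $T$ with its kernel multiplied by $\prod_{\ell\in Z}\chi(\theta_\ell-\theta'_\ell)$. In terms of the Fourier coefficients of $\chi$,

$$T_Z=\sum_{r\in\mathbb Z^Z}\Big(\prod_{\ell\in Z}\hat\chi_{r_\ell}\Big)U^rTU^{-r},\qquad U^r=\prod_{\ell\in Z}U_\ell^{r_\ell}.\tag{4.3}$$

Write $\tilde H=H'+\sum_{\ell\in Z}e(E_\ell)+V$. Here $V$ is the sum of those operators $-\frac12u_p$, $-\frac12u_p^\dagger$ and $9\delta D_x$ that involve $Z$. There are at most $10|Z|$ of them. The operator $H'$ acts on the other links, and a product trial state shows that $\inf H'\ge\mathcal E_0-C|Z|$.

Expand $e^{-\tau\tilde H}$ in a Dyson series in $V$. Consider a term with $n_1$ plaquette insertions and $n_2$ penalty insertions at fixed times. If $m$ lists the electric fields on $Z$, the term acts as

$$|m\rangle\otimes v\ \longmapsto\ \prod_{\ell\in Z}c_\ell(m_\ell)\;|m+s\rangle\otimes\mathcal R(m)v ,$$

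with a fixed shift $s$. The operator $\mathcal R(m)$ depends on $m_\ell$ only for the at most $6n_2$ links touched by a penalty insertion. It obeys

$$\|\mathcal R(m)\|\le2^{-n_1}(9\delta)^{n_2}e^{-\tau\inf H'} .$$

If $n_\ell$ plaquette insertions contain $\ell$, then $c_\ell$ is a product of $n_\ell$ translates of $a$ and one factor $e^{-w^2}$, where

$$w(m_\ell)^2=\int_0^\tau e\big(m_\ell+s_\ell(t)\big)\,dt$$

and $s_\ell(t)$ is the shift accumulated up to time $t$. By (3.1) and Minkowski's inequality, $w$ has Lipschitz constant at most $\eta\sqrt\tau$. Thus $|c_\ell|\le1$ and $\mathrm{Lip}(c_\ell)\le\eta\sqrt\tau\,2^{n_\ell}$.

The operation (4.3) is convolution with $\hat\chi$ in each $m_\ell$. Since $\sum_r\hat\chi_r=\chi(0)=0$, a link untouched by the penalties contributes at most

$$\mathrm{Lip}(c_\ell)\sum_r|r\hat\chi_r|\le C\eta\sqrt\tau\,2^{n_\ell}.$$

Every other link contributes at most $\|\hat\chi\|_1$. Using $\sum_\ell n_\ell\le4n_1$ and $9\delta\le\eta^6$, the convolved term has norm at most $(C\eta\sqrt\tau)^{|Z|}\,8^{n_1}e^{-\tau\inf H'}$. Summing the Dyson series costs a factor $e^{80\tau|Z|}$. Hence

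$$\|T_Z\|\le\epsilon_2^{|Z|},\qquad\epsilon_2=C\eta e^{C\tau}.\tag{4.4}$$

**Both kinds.** The operator $\chi_Y$ commutes with $U^r$, so (4.2) and (4.3) give $\|\chi_YT_Z\|\le\|\hat\chi\|_1^{|Z|}\epsilon_1^{|Y|}$. The geometric mean of this bound and (4.4) is

$$\|\chi_YT_Z\|\le\epsilon_1^{|Y|/2}\big(\|\hat\chi\|_1\epsilon_2\big)^{|Z|/2}.$$

Choose $\tau$ large and then $\eta$ small, so that the right side is at most $\epsilon^{|Y|+|Z|}$. The vector $\psi_X$ is a product of such operators applied to $\psi$. ∎

## 5. The monopoles

Choose branch points $\alpha_p\in[2,4]$, and let $B_p$ be the representative of $\theta_p$ in $(\alpha_p-2\pi,\alpha_p]$. The monopole charge $q=dB/2\pi$ is a bounded integer on each cube, and its total is zero. I label each cube by its corner with the largest coordinates.

I remove the monopoles with a version of the decoder of Bravyi and Haah [15]. Put $Q=10^5$, and let $J$ be the largest integer with $6Q^J\le L$. Starting from $q_0=q$, perform these steps for $j=0,\dots,J-1$:

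- Group the cubes with $q_j\neq0$ into clusters, joining two cubes when their distance is at most $100Q^j$.
- Erase every neutral cluster of diameter at most $10^4Q^j$. To do so, move its charges to one of its cubes along shortest paths, by a rule that depends only on the cluster. Call the remaining charge $q_{j+1}$.

Finally, erase $q_J$ along a fixed spanning tree. The paths are Dirac strings and form an integer plaquette field $n$ with $dn=-q$. The corrected magnetic field $\tilde B=B+2\pi n$ depends only on the plaquette angles and satisfies

$$d\tilde B=0,\qquad\tilde B=d\theta\pmod{2\pi}.\tag{5.1}$$

Let $\mathcal A_j(x)$ be the event that $q_j$ is nonzero somewhere within distance $Q^j$ of $x$.

**Lemma 3.** *If $\eta$ is small enough, then $\mathbb P(\mathcal A_j(x))\le4^{-2^j}$ for $1\le j\le J$ and all $x$, $\alpha$ and $L$.*

*Proof.* **Marked histories.** Extend a history periodically in space and arbitrarily to earlier times, so that it lives on $\mathbb Z^3\times\mathbb Z_{\le0}$. Consider any marks $y_p\in\{0,1\}$ on the space-time plaquettes such that

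$$y_p=0\quad\Longrightarrow\quad|\theta_p|<1\ \ (\mathrm{mod}\ 2\pi).\tag{5.2}$$

The marks need not be periodic.

Label hypercubes and plaquettes by their highest corners, so that each hypercube owns six plaquettes. A hypercube is a *0-block*, and it is *bad* if it owns a plaquette with $y_p=1$. Tile the half-lattice by nested *$j$-blocks* of side $Q^j$. A $(j+1)$-block is bad if it contains at least two bad $j$-blocks. Identify the cubes at time zero with the top layer of hypercubes.

I claim that for each $j\le J$ there is a set $W_j$ of hypercubes with these properties:

1. It contains the support of $q_j$.
2. Each of its finite face-connected components has total charge $q_j$ equal to zero.
3. Each of its points is within distance $Q^j$ of a bad $j$-block.

For $W_0$, take the hypercubes that contain a plaquette with $y_p=1$. Use the branches $\alpha_p$ at time zero and principal values elsewhere. The integer monopole current $dB/2\pi$ is conserved, and it equals $q$ on the top faces. It vanishes on the faces of any hypercube outside $W_0$, because six angles smaller than 1 cannot add up to $2\pi$. The three properties follow.

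The induction uses the following observation. Suppose a connected set lies within distance $\lambda\le101Q^j$ of the bad $j$-blocks and has diameter at least $32s$, where $s=2\lambda+Q^j$. Then each of its points $z$ is within $17s$ of a bad $(j+1)$-block. Indeed, the set has points at distances $0,s,\dots,16s$ from $z$. They give 17 distinct bad $j$-blocks in the ball of radius $17s$ about $z$. This ball meets at most 16 blocks of the next level, so one of these is bad.

Now form $W'$ by adding to $W_j$ a shortest path in the top layer between every two charges at distance at most $100Q^j$. Each cluster lies in one component of $W'$. Let $W_{j+1}$ be the union of those components of $W'$ that either have diameter above $10^4Q^j$ or contain a component of $W_j$ of diameter at least $96Q^j$.

The observation, with $\lambda=101Q^j$ in the first case and $\lambda=Q^j$ in the second, gives property 3.

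In a discarded component, every component of $W_j$ has all its charges in a single cluster. The clusters there are consequently neutral. Their diameters are at most $10^4Q^j$, so they are erased. This gives property 1.

Finite components of $W'$ are neutral, and erasing neutral clusters keeps them neutral. This gives property 2 and proves the claim.

**Counting with amplitudes.** Call the *window* the union of the $j$-blocks within distance $2Q^j$ of $(x,0)$. It consists of at most $5^4$ blocks and has spatial side at most $5Q^j<L$. Its plaquettes are therefore distinct on the torus. Set $y_p=1$ outside the window, and let $\Omega(y)$ indicate that some $j$-block of the window is bad.

In (4.1), insert $1=\chi(\theta_p)+[1-\chi(\theta_p)]$ for each plaquette of the window. Label the two terms by $y_p=1$ and $y_p=0$. Every nonzero term obeys (5.2). By the claim, $\Omega(y)=1$ in every such term when $\theta^0\in\mathcal A_j(x)$. Expanding $\Omega(y)=\sum_X\Omega_X\prod_{p\in X}y_p$, we obtain

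$$\mathbf 1_{\mathcal A_j(x)}\,\psi=\mathbf 1_{\mathcal A_j(x)}\sum_X\Omega_X\psi_X .$$

Lemma 2 then gives

$$\mathbb P(\mathcal A_j(x))^{1/2}\le\|\Omega\|_\epsilon:=\sum_X|\Omega_X|\,\epsilon^{|X|}.$$

I bound this norm by inclusion–exclusion, as in the threshold theorem for coherent noise [16]. The norm is multiplicative for functions of disjoint sets of variables. Let $z_i$ be the norm of the indicator that an $i$-block is bad. Then $z_0=(1+\epsilon)^6-1$.

The indicator of "at least two" is $\sum_{k\ge2}(-1)^k(k-1)e_k$, where $e_k$ is the elementary symmetric polynomial. As long as $Q^4z_i\le1$,

$$z_{i+1}\le\sum_{k\ge2}\frac{k-1}{k!}(Q^4z_i)^k\le Q^8z_i^2 .$$

Fix $\epsilon$ so that $Q^8z_0\le\frac12$. Then $Q^8z_j\le2^{-2^j}$, and $\|\Omega\|_\epsilon\le(1+z_j)^{5^4}-1\le2^{-2^j}$. ∎

Define a random radius $R_x=Q^j$, where $j\in\{1,\dots,J\}$ is the smallest index for which none of $\mathcal A_j(x),\dots,\mathcal A_J(x)$ occurs. Put $R_x=L$ if there is no such index. By Lemma 3 and $L<6Q^{J+1}$, the probability of $R_x=r$ decreases faster than any power of $r$, uniformly in $x$, $\alpha$ and $L$.

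The trial states are built from the phase

$$\varphi(\theta)=\Sigma\cdot\theta+h\cdot\tilde B(\theta),\qquad F=\Sigma+d^*h ,\tag{5.3}$$

in two cases:

- **Charges.** $\Sigma$ is integer, and $h$ is chosen so that $F=\Sigma^\parallel\ne0$. The phase is defined modulo $2\pi$, and phase differences mean distances on the circle.
- **Photons.** $\Sigma=0$, and $h$ is the solution of $d^*h=F$ with the least norm. The phase is a bounded real function.

Let $\|F\|_{x,r}$ be the norm of $F$ restricted to the ball of radius $r$ about $x$, and put $\Delta_x=R_x^8\|F\|_{x,2R_x}$.

**Lemma 4.** *Suppose $(\theta,\alpha)$ and $(\theta',\alpha')$ differ only within distance 2 of $x$. Then*

$$|\varphi-\varphi'|\le C(\Delta_x+\Delta_x').\tag{5.4}$$

*Moreover, there are numbers $v_x$, independent of $\alpha$, such that*

$$(\mathbb E\Delta_x^8)^{1/4}\le v_x,\qquad\sum_xv_x\le C\|F\|^2 .\tag{5.5}$$

*Proof.* Let $R=\max(R_x,R'_x)$, and suppose first that $R=Q^j<L$.

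Step $i$ of the decoder has range at most $Q^{i+1}/4$. So $q_j$ and $q'_j$ agree beyond distance $R$ from $x$, as do the strings drawn before step $j$. Within distance $R$, both charges vanish. Hence $q_j=q'_j$ everywhere, and all later strings coincide.

Write $\theta'=\theta+s$, with $|s_\ell|\le\pi$ and $s$ supported near $x$. By (5.1), the field

$$\zeta=(\tilde B'-\tilde B-ds)/2\pi$$

is integer and closed. It is supported within distance $R+2$ of $x$ and is bounded by $CR^3$. On the dual lattice it is a collection of closed loops, of total length at most $CR^6$, in a box that does not wrap around the torus.

Contracting these loops in the box gives $\zeta=d\sigma$, where $\sigma$ is an integer link field bounded by $CR^6$ and supported within distance $2R$ of $x$. This step would fail in two space dimensions. Now

$$\varphi'-\varphi=F\cdot(s+2\pi\sigma)-2\pi\,\Sigma\cdot\sigma .$$

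The last term is a multiple of $2\pi$, and it vanishes in the photon case. Cauchy–Schwarz gives (5.4).

Suppose next that $R=L$. In the charge case, $F$ has a nonzero integer charge or flux, so $\|F\|\ge1/L$ and (5.4) is immediate. In the photon case, it follows from $\|h\|\le CL\|F\|$ and $\|\tilde B\|\le CL^{9/2}$.

Finally, Minkowski's inequality shows that we may take

$$v_x=\sum_r\Big[\sup_{x',\alpha}\mathbb P(R_{x'}=r)\Big]^{1/4}r^{16}\,\|F\|^2_{x,2r}.$$

Since $\sum_x\|F\|_{x,2r}^2\le Cr^3\|F\|^2$, the decay of the probabilities gives (5.5). ∎

## 6. The charges and the photons

**The energy of the trial state.** Put $f=e^{i\varphi}$. Let $O$ be a term of $\tilde H$, acting on links near a site $x$. Form $\theta'$ by redrawing these links from their conditional distribution given all other links. Then $\theta'$ has the same law as $\theta$.

For each configuration of the other links, choose the constant phase that best approximates $\varphi$ in conditional fourth moment. This writes $f=f_Oe^{i\xi}$, where $f_O$ is unimodular and commutes with $O$. By Lemma 4,

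$$\mathbb E\xi^4\le\mathbb E|\varphi-\varphi'|^4\le Cv_x^2 .$$

Write $O[v]=\langle v,Ov\rangle$. Averaging over $f$ and $\bar f$ cancels the term linear in $\xi$:

$$\tfrac12O[f\psi]+\tfrac12O[\bar f\psi]-O[\psi]=O[\psi\cos\xi]+O[\psi\sin\xi]-O[\psi]\le2\|O\|(\mathbb E\xi^4)^{1/2}.$$

Every term has norm at most $2(1+\kappa S^2)$. Sum over the terms and use (5.5). Since $\tilde H-\mathcal E_0\ge0$, the contribution of $\bar f\psi$ can be dropped. We find

$$\langle f\psi,(\tilde H-\mathcal E_0)f\psi\rangle\le K_1\|F\|^2,\qquad K_1=C(1+\kappa S^2)\ge1 .\tag{6.1}$$

**Proof of (a).** The case $\Sigma^\parallel=0$ is trivial. Otherwise, use the charge case of (5.3), with all $\alpha_p=\pi$.

For a curl-free field $\lambda$, the operator $e^{i\lambda\cdot E}$ shifts $\theta$ by $\lambda$, up to a constant phase. This shift leaves $\tilde B$ unchanged, so $f(\theta+\lambda)=e^{i\lambda\cdot\Sigma}f(\theta)$. Thus $f\psi$ lies exactly in the sector $\Gamma+\Sigma^\parallel$. It remains to return to the spin space.

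Redraw a single link $\ell$ at $x$, as above. The conditional mean of $f$ commutes with $P_\ell$, and $P_\ell\psi=\psi$. Therefore

$$\|(1-P_\ell)f\psi\|^2\le\tfrac12\,\mathbb E|f-f'|^2 .$$

Let $\beta=\sum_{p\ni\ell}|\theta_p|$, with principal values. If $\beta+\beta'<1$, then $\theta_\ell$ changes by at most $\beta+\beta'$ and the monopoles do not change. In that case $|\varphi-\varphi'|\le|F_\ell|(\beta+\beta')$. Combining this with (5.4), we have in all cases

$$|\varphi-\varphi'|\le C(\beta+\beta')(\Delta_x+\Delta'_x).$$

Equation (3.5) gives $\mathbb E\beta^4\le C\delta$. By Cauchy–Schwarz and (5.5),

$$\|(1-P)f\psi\|^2\le\sum_\ell\|(1-P_\ell)f\psi\|^2\le C\delta^{1/2}\|F\|^2\le\tfrac12 ,$$

for small $\delta$, because $\|F\|^2\le4$.

The projector $P$ commutes with $E$ and with the nonnegative operator $\tilde H-\mathcal E_0$. On its range, $H\le\tilde H$. By (6.1), the normalized state $Pf\psi/\|Pf\psi\|$ has energy at most $\mathcal E_0+2K_1\|F\|^2$. ∎

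**Proof of (b).** Use the photon case of (5.3), with $\|F\|=1$. Apply (6.1) to $tF$, divide by $t^2$ and let $t\to0$. This gives $\langle\varphi\psi,(\tilde H-\mathcal E_0)\varphi\psi\rangle\le K_1$.

Let $A$ be the average of $\varphi$ over independent uniform branch points $\alpha_p\in[2,4]$. By convexity,

$$\langle A\psi,(\tilde H-\mathcal E_0)A\psi\rangle\le K_1 .\tag{6.2}$$

I next show that $A$ is almost conjugate to $F\cdot E$. At fixed integers $(B-d\theta)/2\pi$, the function $\varphi$ equals $F\cdot\theta$ plus a constant. Under the average over $\alpha$, these integers are independent. The one on $p$ is random only when $\theta_p\in(2,4)$ modulo $2\pi$, and its two values then have probabilities linear in $\theta_p$. Hence $A$ is Lipschitz, and

$$\partial_\ell A=F_\ell+\frac12\sum_{p\ni\ell}\pm\,\mathbf 1[\theta_p\in(2,4)]\;\overline{\varphi|_{\alpha_p=2}-\varphi|_{\alpha_p=4}}\ .$$

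The bar denotes the average over the other branch points.

By (3.5), the indicator has probability at most $C\delta$. Lemma 4 then gives $|\mathbb E\,\partial_\ell A-F_\ell|\le C(\delta v_x)^{1/2}$ for a link $\ell$ at $x$. Using (5.5) once more, we obtain for every vacuum

$$i\,\langle\psi,[F\cdot E,A]\psi\rangle=\sum_\ell F_\ell\,\mathbb E\,\partial_\ell A\ \ge\ 1-C\delta^{1/2}\ \ge\ \tfrac12 .$$

What remains is a zero-temperature Bogoliubov argument [17]. Average over an orthonormal basis of vacua. The intermediate states in the range of $\Pi$ contribute the trace of a commutator of finite matrices, which vanishes. Hence $|\langle(F\cdot E)(1-\Pi)A\rangle|\ge\frac14$.

The operator $F\cdot E$ preserves the physical charge-free space, where $\tilde H=H$. Cauchy–Schwarz and (6.2) therefore give

$$\sum_{\omega>0}\frac{\nu_F(\omega)}\omega\ge\frac1{16K_1}.\tag{6.3}$$

On the other hand, $[F\cdot E,u_p]=(dF)_p\,u_p$. This gives the sum rule

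$$\sum_{\omega>0}\omega\,\nu_F(\omega)=\frac12\sum_p(dF)_p^2\,\langle\mathrm{Re}\,u_p\rangle\le\frac12\|dF\|^2 .$$

Energies above $4K_1^{1/2}\|dF\|$ thus contribute at most $1/(32K_1)$ to (6.3). The lower energies contribute at least $1/(32K_1)$. This proves (2.3), and both parts of the theorem hold with $K=32K_1$. ∎

## 7. Remaining challenges

The theorem leaves several problems open for theory and experiment.

- **Small spin.** The value of $S_0$ that follows from the proof is enormous. Ref. [6] suggests that spin 1 or 2 may already be enough, and nothing here decides this.
- **The exact infrared theory.** I obtain upper bounds on the photon and charge energies and a lower bound on the susceptibility. I have not proved a matching lower bound on the photon energy, the $1/r$ form of the potential, or a free-field scaling limit.
- **Non-abelian links.** The proof uses the integer conservation law of U(1) monopoles. It does not address confinement or asymptotic freedom for the $SU(N)$ links of [1].
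- **Laboratory interactions.** I assume exact local symmetry and the plaquette term in (2.2). Engineering them with atoms is a separate problem.

## 8. Conclusions

I have shown that composite U(1) links with a fixed, finite number of constituents give a dynamical gauge field at arbitrarily large distances. Static charges are deconfined and transverse excitations are gapless, with bounds independent of the volume. This holds even at $g=0$, where the Hamiltonian contains only the plaquette term. To reach the Coulomb phase, a simulator of this kind does not need more atoms per link as the lattice grows.
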